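# The Legendrian unknot cannot be recognized in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$, no algorithm decides whether a Legendrian $n$-sphere in standard contact $\mathbb R^{2n+1}$ is the standard unknot, whether it is loose, or whether its contact homology vanishes. No algorithm decides whether a Stein fillable contact structure on $S^{2n+1}$ is standard.

## 1. Introduction

Harper and Sullivan [HS] proved a van Kampen theorem for the Legendrian contact algebra, in order to compute it from pieces. Since then, Rutherford and Sullivan [RS] have presented this algebra combinatorially for all Legendrian surfaces in one-jet spaces. Ganatra, Pardon and Shende [GPS] have proved a general gluing theorem for wrapped Fukaya categories. The purpose of such computations is to tell Legendrians apart. We use the gluing theorem to show that, from dimension five on, no algorithm can do this.

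The best previous results are the following.

- In $\mathbb R^3$, Legendrian isotopy is decidable (Dynnikov–Prasolov [DP]).
- Contactomorphism of simply connected contact manifolds is undecidable in dimensions at least 11 (Seidel [S1, §6]).
- On spheres of odd dimension at least 15, a certain nonstandard contact structure cannot be recognized (McLean [McL]).
- Stable tame isomorphism of abstract semifree dg algebras is undecidable (Manolescu–Rozenblyum [MR]).

Seidel and McLean encode a group as the fundamental group of a high-dimensional Lagrangian. This fails in contact dimension five, where the Lagrangians are 3-manifolds. I know of no earlier undecidability theorem for Legendrian isotopy in $\mathbb R^{2n+1}$.

Fix a finitely presented group $Q$ with unsolvable word problem. Write $LCH$ for the homology of the Legendrian contact algebra and $SH$ for symplectic cohomology, both over $\Bbbk=\mathbb Z/2$.

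**Theorem 1.** *Let $n\ge 2$. There is an algorithm which, given a word $w$ in the generators of $Q$, produces Legendrian spheres $U_w,\Lambda_w\subset\mathbb R^{2n+1}$ and a contact structure $\xi_w$ on $S^{2n+1}$. The structure $\xi_w$ is filled by a Weinstein domain $Z_w$ diffeomorphic to a ball, and:*

1. *If $w=1$ in $Q$, then $U_w$ is Legendrian isotopic to the standard unknot, $\Lambda_w$ is loose, and $Z_w$ and $\xi_w$ are standard.*
2. *If $w\ne1$ in $Q$, then $LCH(U_w)$ is not isomorphic to that of the unknot, $LCH(\Lambda_w)\neq0$, $SH(Z_w)\ne0$, and $\xi_w$ is not contactomorphic to the standard structure.*

Section 7 specifies how these objects are encoded by finite data.

**Corollary 2.** *For each $n\ge2$, the following are undecidable:*

- *whether a Legendrian $n$-sphere in $\mathbb R^{2n+1}$ is the standard unknot;*
- *whether it is loose;*
- *whether its contact algebra is acyclic;*
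- *whether its contact algebra is stable tame isomorphic to that of the unknot;*
- *whether a Stein fillable contact structure on $S^{2n+1}$ is standard.*

Dimension five is optimal for the first problem by [DP]. It is optimal for the last because $S^3$ has only one fillable contact structure. All our spheres are smoothly unknotted.

**Outline.** We place a group with unsolvable membership problem in the monodromy of a surface bundle over a surface. Over two boundary circles of the base we put two Legendrian complexes. If some path between the circles has trivial holonomy, the complexes combine along it to give a loose chart. Otherwise we glue together a nonzero module, of infinite rank, over the Fukaya category. Handle moves then transfer this dichotomy to a single sphere in standard space.

Removing topology by attaching handles is an idea of Seidel [S1]. Section 6 uses ideas of Lazarev [L] and Lazarev–Sylvan [LS]. Gluing across twisted necks also appears in Kartal [K].

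## 2. Tools

Weinstein domains have dimension $2n+2\ge6$ unless stated otherwise, and $\mathbb B$ is the standard ball. We identify Legendrians in $\mathbb R^{2n+1}$ with Legendrians in $\partial\mathbb B$.

Write $\mathcal W(X,\mathfrak f)$ for the wrapped Fukaya category with stop $\mathfrak f$, over $\Bbbk$ and graded modulo 2. Modules are $A_\infty$-modules of arbitrary rank, up to quasi-isomorphism. A Lagrangian also denotes its Yoneda module.

Let $V$ be a graded vector space of countably infinite dimension in each degree. We suppress grading shifts. This is harmless when gluing, because we may first tensor every module with $V$.

We use the following known results.

**(T1) Flexibility** [Mu; CE, Chapters 7 and 14].

- Let $(Y,\alpha)$ be the part of $J^1\mathbb R$ above a rectangle in the front plane. A Legendrian is loose if it meets an open set $(Y\times T^*D^{n-1},\alpha-p\,dq)$ exactly in (a zigzag)$\times D^{n-1}$.
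- Loose Legendrians and subcritical isotropic embeddings satisfy the existence and uniqueness $h$-principles.
- A domain built from subcritical handles and handles along loose spheres is *flexible*. Almost symplectomorphic flexible domains are deformation equivalent. In particular, a flexible ball is standard.

**(T2) Gluing along hypersurfaces** [A]. Suppose a Weinstein domain $N$ is embedded twice, disjointly, as a hypersurface in $\partial X$. Gluing the two copies attaches one $(j+1)$-handle for each $j$-handle of $N$. The subcritical handles are attached in an arbitrarily small neighbourhood of the subcritical parts of the two skeleta. Outside that neighbourhood, the critical attaching spheres are the top cells of the skeleta. The critical cocores are the corresponding linking discs.

**(T3) Structure of $\mathcal W$** [GPS, §1]. For Weinstein sectors with mostly Legendrian stops:

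- $\mathcal W$ is deformation invariant and is generated by cocores and linking discs. A hypersurface stop may be replaced by its skeleton.
- The Künneth functor is a Morita equivalence. We write $\boxtimes$ for the resulting product of modules.
- Removing part of a stop takes the quotient by its linking discs. Hence a module vanishing on those discs descends to the smaller stop.

**(T4) The van Kampen theorem** [GPS, homotopy pushout formula]. Let $X=X_1\cup X_2$ be a union of sectors along a hypersurface with neighbourhood $N\times T^*I$. Suppose $N$ is Weinstein and the stop avoids the hypersurface. Then the homotopy pushout of $\mathcal W(X_1)\leftarrow\mathcal W(N)\to\mathcal W(X_2)$ embeds fully faithfully in $\mathcal W(X)$. So two modules on the pieces that are isomorphic on $N$ are restrictions of one module on $X$.

**(T5) Vanishing and surgery.**

- $SH(X)=0$ if $X$ is flexible [MS], or if $\partial X$ is the standard contact sphere [S1, Corollary 6.5].
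- If $SH(X)=0$, then $\mathcal W(X)=0$ [R].
- If a handle is attached to $\mathbb B$ along a Legendrian sphere $\Lambda$, its cocore has wrapped Floer algebra $LCH(\Lambda)$ [BEE, EL].

**Lemma 3.** *Let $X'$ be obtained from $X$ by attaching a handle along an isotropic sphere $L$.*

*(a) A Lagrangian disjoint from $L$ that is nonzero in $\mathcal W(X)$ is nonzero in $\mathcal W(X')$.*

*(b) Let $S\subset\partial X$ be a loose Legendrian disjoint from $L$. If $L$ is subcritical, or loose in the complement of $S$, then $S$ is loose in $\partial X'$.*

*Proof.* (a) Pull the Yoneda module back to $\mathcal W(X,L)$. It vanishes on the attaching hypersurface by (T3). Glue it to the zero module on the handle using (T4).

(b) A loose chart for $S$ is a ball meeting $S$ in an unknotted disc. A smooth isotopy preserving $S$ therefore pushes $L$ off the chart. By (T1), an isotropic isotopy of $L$ in $\partial X\setminus S$ does the same. The chart then survives the surgery. ∎

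## 3. Curves on a surface

### 3.1. A group action

Write $Q=\langle x_1,\dots,x_m\mid r_1,r_2,\dots\rangle$. Let $G$ be the product of two free groups on $x_1,\dots,x_m$. Let $H\subset G$ be generated by the elements $(x_i,x_i)$ and $(1,r_j)$, which we list as $h_1,\dots,h_k$. Put $g_w=(1,w)$. Mihailova [Mi] showed that
$$g_w\in H\iff w=1\text{ in }Q.$$

Let $\Sigma$ be a disc with $2m+2$ holes, with $m+1$ of them in each of two disjoint subdiscs. In each subdisc, move one hole by translations around the other $m$. This defines a homomorphism from $G$ to the mapping class group of $\Sigma$ rel boundary. It preserves the planar framing up to homotopy rel boundary.

Let $r$ be an embedded arc joining the two mobile holes. Then
$$g\neq1\ \Longrightarrow\ gr\text{ is not homotopic to }r\text{ rel endpoints}.\tag{1}$$
To see this, fill in the mobile holes. The two components of $g$ then multiply $r$, at its two ends, by elements of two different free factors of the fundamental group.

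Take two copies $\Sigma,\Sigma'$ with the same orientation. Join the initial points of $r,r'$ by a *front band* and their terminal points by a *back band*. All bands respect orientations. Call the result $F_0$.

The arcs $r,r'$ and the cores of the bands form a simple closed curve $\delta$. Let $G$ act on both copies simultaneously, and by the identity elsewhere.

### 3.2. The configuration

Identify a neighbourhood of $\delta$ with $(\mathbb R/4\mathbb Z)\times[-1,1]$, with $\delta$ the middle circle. The front band is $[-\frac12,\frac12]\times[-1,1]$ and the back band is $[\frac32,\frac52]\times[-1,1]$. Define:

- $u_1$, the straight arc from $(-\frac14,-1)$ to $(-\frac74,1)$;
- $u_2$, the straight arc from $(\frac14,-1)$ to $(\frac74,1)$;
- $v$, the arc $u_1\cup([-\frac14,\frac14]\times\{-1\})\cup u_2$, pushed slightly into the region between $u_1$ and $u_2$;
- $\gamma=[-\frac13,\frac13]\times\{-1\}\subset\partial F_0$.

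Attach a rectangle to $F_0$ along $\gamma$. Attach two bands from its opposite side to the upper endpoints of $u_1$ and $u_2$. Running through the rectangle and these bands closes $u_1,u_2$ to disjoint curves $\tau_1,\tau_2$.

Next slide the left endpoint of $v$ across the upper endpoint of $u_1$. Join the two endpoints of $v$ by a third band. This closes $v$ to a curve $\sigma$.

Let $F$ be the resulting surface with cylindrical ends added, and extend $\gamma$ to a proper line. The action of $G$ extends by the identity and preserves a framing of $F$ up to homotopy. We have
$$|\gamma\cap\tau_i|=|\delta\cap\tau_i|=|\sigma\cap\tau_1|=1,\qquad
\tau_1\cap\tau_2=\sigma\cap\tau_2=\sigma\cap\gamma=g\delta\cap\gamma=\varnothing .$$

For exact curves $\tau,c$ meeting once, there is Seidel's exact triangle $\tau\to c\to T_\tau c$, where $T_\tau$ is the Dehn twist [S2, §17]. Orient $F$ so that, in the coordinates above, $T_\tau$ makes $c$ turn left on meeting $\tau$. Write $T_i=T_{\tau_i}$, and let $i(\cdot,\cdot)$ denote geometric intersection number.

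**Lemma 4.** *The curve $\delta''=T_2^{-1}T_1\delta$ can be isotoped off $\gamma$. For every closed curve $c\subset F_0$, we have $i(T_1\sigma,c)\le i(u_2,c)$.*

*Proof.* Follow $\delta''$ from left to right. It turns up $u_1$, goes around $\tau_1$, and crosses $\gamma$ upwards. It then follows $u_1$, $\delta$ and $u_2$, and crosses $\gamma$ downwards. These are its only two crossings with $\gamma$. They cancel across the trapezoid bounded by $\gamma,u_1,\delta,u_2$.

The curve $\sigma$ runs up the right side of $u_1$ and then crosses it leftwards. So $T_1\sigma$ turns back down $u_1$, and the two passages along $u_1$ cancel. What remains in $F_0$ is one arc parallel to $u_2$ and a boundary-parallel arc. ∎

**Lemma 5.** *If $g\ne1$, then $i(v,g\delta)=i(u_1,g\delta)+i(u_2,g\delta)$.*

*Proof.* Work in the universal cover of $F_0$, which is a tree of lifts of $\Sigma$, $\Sigma'$ and the two bands. Fix a lift of the front band. Let $D$ be its union with the two adjacent lifts $\tilde\Sigma,\tilde\Sigma'$.

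Let $e_0$ be a point on the lifted $\gamma$. The lifts of $u_1,u_2$ starting on this lift of $\gamma$ end at boundary points $e_1,e_2$. These lie on lifts $B,B'$ of the back band.

The three intersection numbers count the lifts of $g\delta$ that separate the corresponding pairs among $e_0,e_1,e_2$. It therefore suffices to show that no lift separates $e_0$ from both $e_1$ and $e_2$.

Such a lift would meet both lifted arcs, so it would cross our front band. Exactly one lift $\ell$ crosses that band. It leaves $D$ through back bands $B_g,B_g'$ and never returns. By (1), $B_g\ne B$ and $B_g'\ne B'$.

The identification $\tilde\Sigma\cong\tilde\Sigma'$ preserves orientation and the attaching interval of the front band. So $B,B_g$ occur along the boundary in the same order as $B',B_g'$. The pairs $\{B,B'\}$ and $\{B_g,B_g'\}$ therefore alternate around $D$. Hence $\ell$ separates $e_1$ from $e_2$, and cannot separate $e_0$ from both. ∎

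### 3.3. Exact representatives

Choose a Liouville form $\lambda$ on $F$ equal to $-y\,dx$ on a strip $\{|x|<\epsilon\}\times\mathbb R_y$ about $\gamma=\{x=0\}$. The classes of $\tau_1,\tau_2$ are independent. By adding a closed form that vanishes near $\gamma$, we may assume both curves are exact.

We use these standard consequences of Moser's argument and the flux homomorphism.

- Mapping classes have compactly supported exact representatives, unique up to Hamiltonian isotopy. Homologically nontrivial simple closed curves have exact representatives, unique in the same sense.
- A connected finite-type open subsurface whose ends all have infinite area is symplectomorphic to a complete Weinstein surface [GS]. A symplectic flow within the subsurface makes its skeleton, or a given homologically nontrivial curve, $\lambda$-exact.

The second fact applies to $F\setminus\gamma$ and to $F\setminus(\gamma\cup\tau_i)$. The latter is connected because $\delta$ crosses $\tau_i$ once. A *rose* is a graph with one vertex; its edges are *petals*. We obtain:

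- an exact representative of $\sigma$ in $F\setminus(\gamma\cup\tau_2)$;
- an exact rose $R$ that is a spine of $F\setminus\gamma$;
- an exact rose $R'$ that is a spine of $F\setminus(\gamma\cup\tau_1)$.

Regard $\tau_1,\tau_2,\sigma$ as roses with one petal. Extend each of these five roses to a rose that is a spine of $F$, with straight edges in a Darboux chart at the vertex. Make the new petals exact by pushing them into the complementary regions, which have infinite area.

Each resulting spine is the skeleton of a Weinstein form $\lambda+df$, with $f$ locally constant at infinity. Indeed, take the standard handle form near the spine and extend it over the complementary annuli by Moser's argument.

For $R$ we add one petal, dual to $\gamma$. For $R'$ we add two, dual to $\gamma$ and to an arc $t$. The arc $t$ agrees with $\tau_1$ outside a thin strip about $\gamma$. Inside the strip, its two ends run to infinity on the two sides of $\gamma$.

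Say that a $\mathcal W(F)$-module is *carried by* one of the five roses if it vanishes on the arcs dual to the added petals. Say that it *fills* the rose if, in addition, it is nonzero on the arc dual to each petal of the rose. The direct sum of the petals of a rose, regarded as exact closed curves, fills that rose.

### 3.4. Two filtrations

Put
$$M=\bigoplus_{h\in H}h\delta .$$
Then $hM\cong M$ for all $h\in H$. We list the quotients of a filtration starting with the submodule.

**Proposition 6.**

*(A) $M$ has a four-step filtration whose quotients fill $\tau_1,R,R,\tau_2$.*

*(B) If $g\notin H$, then $gM$ has a four-step filtration whose quotients fill $\sigma,\sigma,R',R'$.*

*Proof.* It suffices to find filtrations with quotients
$$(\tau_1,\ \text{carried by }R,\ \tau_2)\qquad\text{and}\qquad(\text{carried by }\sigma,\ \text{carried by }R').$$
Indeed, for each repeated rose we can add the acyclic cone of the identity on a module filling that rose. We place the two terms of the cone in the two consecutive steps.

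(A) The triangles $\tau_1\to\delta\to T_1\delta$ and $\delta''\to T_1\delta\to\tau_2$ filter $\delta$ with quotients $\tau_1,\delta'',\tau_2$. By Lemma 4, $\delta''$ is carried by $R$. So is every $h\delta$. Put all summands with $h\neq1$ in the middle step.

(B) Each summand of $gM$ is a curve $c=g'\delta$ with $g'\ne1$. Take it exact and disjoint from $\gamma$.

For nonisotopic exact curves, the rank of $HF$ is the geometric intersection number [dRS]. The curve $c$ is not isotopic to $\sigma$, $\tau_1$ or $T_1\sigma$, since each of these runs once over a band outside $F_0$. A bigon cannot have a side running once over such a band, so
$$i(\sigma,c)=i(v,c),\qquad i(\tau_1,c)=i(u_1,c).$$

Consider the exact sequence
$$HF(T_1\sigma,c)\longrightarrow HF(\sigma,c)\longrightarrow HF(\tau_1,c).$$
By Lemmas 4 and 5, the three ranks are, in order, at most $i(u_2,c)$, exactly $i(u_1,c)+i(u_2,c)$, and exactly $i(u_1,c)$. So the second map is onto. This map is composition with the generator of $HF(\tau_1,\sigma)=\Bbbk$.

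Choose a graded subspace $K\subset HF(\sigma,c)$ that maps isomorphically. Complete the evaluation map to a triangle
$$\sigma\otimes K\to c\to N_c .$$
Then $N_c$ vanishes on $\tau_1$ and on $\gamma$.

It also vanishes on $t$. Choose the strip defining $t$ disjoint from $\sigma$ and $c$. Every component of the strip minus $t$, or minus $\tau_1$, is unbounded. So the bigons and triangles that compute the evaluation map avoid the strip, and they are the same for $t$ as for $\tau_1$.

Thus $N_c$ is carried by $R'$. Sum these triangles over all summands $c$. ∎

## 4. A six-dimensional pair for each word

### 4.1. Construction

Let $W_0$ be a planar surface with $2k+2$ boundary circles. Join $k$ pairs of these circles by annular necks. Attach one further neck to one of the two remaining circles. The resulting surface $W$ has two boundary circles: $A\subset\partial W_0$, and $B$ at the end of the last neck.

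Let $\mathbb H=T^*[0,\infty)$ carry the Liouville form $-p\,ds+d(\kappa(s)p)$. Here $\kappa=0$ near $0$, $0\le\kappa'\le\frac12$, and $\kappa'=\frac12$ for large $s$. This is the half-plane sector. Its boundary at infinity is an interval, with coordinate $\vartheta$.

Attach a copy of $T^*S^1\times\mathbb H$ to $T^*W$ along each of $A$ and $B$. We call these copies the *ends*. The result $(P,\lambda_P)$ is the convex completion of $T^*W$.

Let $E_w\to P$ be the flat $F$-bundle that is trivial over $W_0$ and over the ends, with holonomies $h_1,\dots,h_k,g_w$ across the necks. Here we fix compactly supported exact representatives of the generators of $G$ and compose them.

Give $E_w$ the Liouville form $\lambda_P+\theta$, where $\theta=\lambda$ away from the necks. On a neck with holonomy $\varphi$, write $\varphi^*\lambda=\lambda+d\psi$ with $\psi$ compactly supported, and set
$$\theta=\lambda+d(\chi\psi),$$
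where $\chi$ increases from $0$ to $1$ along the neck. Compared with the product Liouville field, the extra terms are bounded and vanish near infinity in $F$. So $E_w$ is a Liouville manifold.

Over each end, the boundary at infinity contains the chart
$$T^*S^1\times F\times I_\vartheta,\qquad\text{with contact form }-p\,dq+\lambda+d\vartheta .$$
An exact rose in $F$ lifts to a Legendrian graph in $F\times I_\vartheta$. After scaling $\lambda$, our lifts lie in thin slabs of $\vartheta$-values. Place them in disjoint slabs, in the order
$$\tau_1,R,R,\tau_2\quad\text{at }A,\qquad\qquad \sigma,\sigma,R',R'\quad\text{at }B.\tag{2}$$
We use the same direction along $I_\vartheta$ at both ends; it is specified in §4.3.

Let $\mathfrak f$ be the union of the products of these eight graphs with the zero section $S^1$. It is the skeleton of a Weinstein hypersurface, whose components are products of $D^*S^1$ with ribbons of the roses.

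**Theorem 7.**

*(i) $E_w$ is deformation equivalent to a subcritical Weinstein manifold, and its complex tangent bundle is trivial.*

*(ii) If $w\ne1$, every linking disc of $\mathfrak f$ is nonzero in $\mathcal W(E_w,\mathfrak f)$.*

*(iii) If $w=1$, the torus $S^1\times\tau_2$ is loose in the complement of the rest of $\mathfrak f$.*

### 4.2. Proof of (i)

Since $W$ has boundary, $\lambda_P$ deforms to a Weinstein form with critical points of index at most one. Work on compact domains and replace $\lambda_P$ by $C\lambda_P$ with $C$ large. This deformation then induces a Liouville deformation of $E_w$. Deform $\theta$ by an exact form so that, near each critical fibre, it is pulled back from a Weinstein form on $F$.

The horizontal part of the Liouville field differs from the Liouville field of $P$ by $O(1/C)$. So the Morse function of $P$ is Lyapunov away from the critical fibres. Near those fibres the field is a product. Adding a small fibrewise Morse function there gives a Weinstein structure with indices at most $1+1=2$.

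The bundle $TP$ is trivial. The vertical tangent bundle is trivial because $P$ retracts to a graph and the holonomy preserves a framing up to homotopy. ∎

### 4.3. Proof of (ii)

Cut $E_w$ over the boundary circles of $W_0$ and of the necks. Each cut has a neighbourhood $(F\times T^*S^1)\times T^*I$ and misses $\mathfrak f$. We construct compatible modules on the pieces.

*The central piece.* Embed $W_0$ in $S^2$. Pull back the module of the zero section of $T^*S^2$ to obtain a module $\mathcal O$ on $T^*W_0$. It has rank one on cotangent fibres.

The algebra $\Bbbk[z^{\pm1}]$ of $T^*S^1$ has only one module of rank one. Hence $\mathcal O$ restricts to the zero section on each boundary copy of $T^*S^1$. Use the module $M\boxtimes\mathcal O$. Its restriction to each cut is
$$M\boxtimes S^1=\bigoplus_{h\in H}(h\delta\times S^1).$$

*The necks.* Scaling $\psi$ to zero deforms a neck to a product sector. So restriction to either side is an equivalence of module categories. The resulting equivalence between the two sides sends a compact exact torus $c\times S^1$ to $\varphi(c)\times S^1$.

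Since $h_jM\cong M$, our module extends over the first $k$ necks. It also extends over the last neck, with restriction $g_wM\boxtimes S^1$ at $B$.

*The ends.* The half-plane $\mathbb H$ with four stops has the category of the $A_4$ quiver. A module over it is a complex with a four-step filtration. The whole complex is its value on the sector boundary. The successive quotients are its values on the linking discs, in order along $I_\vartheta$. This is the direction used in (2).

By Künneth, a four-step filtered $\mathcal W(F)$-module gives a module on $F\times\mathbb H$ stopped at four parallel copies of $F$. Deform each copy to the graph of the appropriate function $f$ from §3.3. Its skeleton becomes the lift of the chosen spine.

If the corresponding quotient is carried by the rose, stop removal lets us delete the added petals. If the quotient fills the rose, the module is nonzero on every remaining linking disc.

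Apply this to Proposition 6(A) at $A$. Since $g_w\notin H$, we can apply it to Proposition 6(B) at $B$. Take the product with the zero section of $T^*S^1$.

The modules now agree on all cuts, so (T4) glues them to a module over $\mathcal W(E_w,\mathfrak f)$. This module is nonzero on every linking disc, so every linking disc is nonzero. ∎

### 4.4. Proof of (iii)

*Step 1: a band with trivial holonomy.* The holonomies of paths from $A$ to $B$ represent all elements of $g_wH$. This coset contains $1$.

The bundle extends over the closed surface obtained by capping $A$ and $B$. In that surface, every homotopy class of paths between the two cap centres has an embedded representative: take an embedded arc and push one endpoint around a loop by an ambient isotopy. So there is an embedded arc $\beta\subset W$ from $A$ to $B$ whose holonomy is isotopic to the identity.

After a Hamiltonian isotopy of the representative of $g_w$, this holonomy is the identity. In the flat trivialization over a band about $\beta$, we have $\theta=\lambda+d\Psi$. The function $\Psi$ vanishes near $A$, near $B$, and near infinity in $F$. Subtracting the differential of a cutoff of $\Psi$ makes $\theta=\lambda$ over a smaller band.

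These deformations are fixed over the ends. By Gray's theorem they do not change the pair $(\partial_\infty E_w,\mathfrak f)$.

Extend the band through both ends. Over it, $E_w$ is the Liouville product
$$T^*(-1,1)\times F\times\mathbb C,\qquad \mathbb C=\mathbb H\cup T^*\beta\cup\mathbb H .$$
Put $Y=\partial_\infty(F\times\mathbb C)$. Then $\partial_\infty E_w$ contains $T^*(-1,1)\times Y$. There the stop is the product of the zero section with eight graphs in $Y$.

By (T1), it suffices to find a zigzag chart on $\tau_2$ in $Y$ that misses the other seven graphs. We may apply contactomorphisms of $Y$ first, since they extend to the product by rescaling the cotangent coordinate.

*Step 2: a crossing.* Deform the Liouville form on $\mathbb C$, with compact support, to $\rho^2d\vartheta$ in polar coordinates. This does not change the pair formed by $Y$ and the graphs. The graphs lie in $(F\times S^1,\lambda+d\vartheta)$, in the cyclic order
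$$\tau_1,\ R,\ R,\ \tau_2,\ \sigma,\ \sigma,\ R',\ R'.$$

Since $\tau_2\cap\sigma=\varnothing$ in $F$, we can translate $\tau_2$ in $\vartheta$ past both copies of $\sigma$. Since $\tau_1\cap R'=\varnothing$, we can translate $\tau_1$ the other way past both copies of $R'$. Since $\tau_1\cap\tau_2=\varnothing$, we can then give $\tau_1$ and $\tau_2$ the same value of $\vartheta$ where they cross $\gamma$.

Only $\tau_1$ and $\tau_2$ meet a thin strip $|x|<\epsilon$ about $\gamma$. Over the strip the contact form is $d\vartheta-y\,dx$. Their fronts in the $(x,\vartheta)$-cylinder are two graphs crossing once transversely.

After an isotopy of fronts, and the symmetry $(x,y)\mapsto(-x,-y)$ if necessary, we may assume that near the crossing $\tau_1$ is $\{\vartheta=0,\ y=0\}$ and $\tau_2$ crosses it with positive slope.

*Step 3: a zigzag.* The part of $Y$ over the strip with $y>0$, together with the adjacent arc of the binding $\rho=0$, is
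$$(-\epsilon,\epsilon)\times\mathbb C,\qquad\text{with contact form }\rho^2d\vartheta-dx .$$
The change of coordinates is $y=\rho^{-2}$. Near the crossing, $\tau_1$ misses this chart. Write $\zeta=\rho e^{i\vartheta}$ and consider the arcs
$$\zeta=\eta-s^2+is,\qquad x=\tfrac13s^3+\eta s,\qquad |s|\le s_0,$$
with $s_0$ small and $|\eta|\ll s_0^2$. They are embedded. They are Legendrian because $\operatorname{Im}(\bar\zeta\,d\zeta)=(s^2+\eta)\,ds=dx$.

For $\eta>0$, the front is a graph with $-\pi<\vartheta<\pi$ that crosses $\vartheta=0$ once, with positive slope. So we may isotope $\tau_2$ to contain this arc.

Now decrease $\eta$ to a negative value. Cut off the isotopy near $s=\pm s_0$, where the fronts remain graphs away from $\vartheta=0$. This is a Legendrian isotopy in the complement of the other graphs.

For $\eta<0$ we have $\operatorname{Re}\zeta<0$, so the new front misses $\vartheta=0$. It has two cusps, at $s=\pm\sqrt{-\eta}$. Its slope $y=|\zeta|^{-2}$ strictly decreases with $|s|$. The middle branch is therefore the steepest at every $x$, and the three branches meet only at the cusps. This is a zigzag disjoint from all other fronts. ∎

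## 5. The sphere $\Lambda_w$

Consider a Weinstein domain presented as a subcritical domain $X^0$ with critical handles attached along a link $L\subset\partial X^0$. Call it a *test domain for $w$* if:

- when $w=1$, some component of $L$ is loose in the complement of the others;
- when $w\ne1$, every critical cocore is nonzero in the wrapped Fukaya category.

A loose chart meets its Legendrian in a disc. So the chart can be moved off a given lower-dimensional skeleton of that Legendrian, by a contact isotopy that preserves the Legendrian and is supported near it.

**Lemma 8.** *There is a test domain of dimension $2n+2$ for which $X^0$ is connected and has trivial complex tangent bundle.*

*Proof.* Replace $(E_w,\mathfrak f)$ by $(E_w\times T^*T^{n-2},\mathfrak f\times T^{n-2})$. All parts of Theorem 7 persist, with (ii) following from Künneth.

Glue two copies of this pair along the Weinstein hypersurface whose skeleton is the stop. By (T2), the result is a subcritical domain with one critical handle for each top cell of the stop. The identical trivializations of the two tangent bundles extend over the gluing region.

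If $w=1$, move the loose chart of Theorem 7(iii) off the subcritical skeleton. It becomes a loose chart for one attaching sphere in the complement of the others.

If $w\neq1$, take the direct sum of the Yoneda modules of the linking discs on each copy, and glue by (T4). The resulting module is nonzero on each cocore. ∎

**Lemma 9 (merging).** *Let $L_1,L_2$ be two attaching spheres of a test domain. Remove their handles, and glue $D^*L_1$ to $D^*L_2$ using an isometry of $S^n$. The result is a test domain. Its subcritical part has one new 1-handle, and $L_1,L_2$ are replaced by their connected sum through that handle.*

*Proof.* The description is (T2). A loose chart can be moved off the feet of the 1-handle, which settles the case $w=1$.

Suppose $w\ne1$, and let $C_i$ be the critical cocores. Each $C_i$ is nonzero, and wrapped Floer groups have countable dimension. So the module $\bigoplus_iC_i\otimes V$ has value isomorphic to $V$ on every cocore.

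Restrict this module to the sector obtained by removing the two handles. Each handle is a copy of $T^*D^{n+1}$, whose modules are just complexes. The restrictions to the two boundary copies of $T^*S^n$ are thus pulled back from the same complex $V$. They are isomorphic under the gluing isometry, which extends over the disc.

By (T4) they glue across a neck $T^*(S^n\times I)$. The resulting module has value $V$ on every cocore of the new domain. ∎

Merge all the attaching spheres in Lemma 8. We obtain a test domain $X^0\cup h_S$ with one critical handle $h_S$, attached along a sphere $S$. The domain $X^0$ is still connected and has trivial complex tangent bundle.

**Lemma 10.** *One can turn $X^0$ into the standard ball by attaching handles disjoint from $S$, each of which is subcritical or attached along a sphere that is loose in the complement of $S$.*

*Proof.* Kill $\pi_1,\dots,\pi_{n-1}$ by handles of index at most $n$. The subcritical $h$-principle lets us frame them so that the complex trivialization extends. Their attaching spheres miss $S$ by general position.

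The resulting subcritical domain is $(n-1)$-connected and parallelizable. By Smale's theory it is a boundary connected sum of copies of $S^n\times D^{n+2}$. Two framings of $S^n\times D^{n+2}$ inducing the same orientation are related, up to homotopy, by a diffeomorphism twisting the disc fibres. So the domain is almost symplectomorphic to a boundary connected sum of copies of $D^*S^n\times D^2$. By (T1) it is deformation equivalent to that sum.

In each summand, take the Legendrian sphere $S^n\times\{1\}$ and perturb it off $S$. Replace it, inside a small neighbourhood, by a formally isotopic loose sphere. Attaching handles along these spheres gives a flexible ball, which is standard. ∎

Let $\Lambda_w\subset\partial\mathbb B$ be the image of $S$. By Lemma 3, $\mathbb B\cup h_{\Lambda_w}$ is a test domain.

If $w=1$, then $\Lambda_w$ is loose, and $LCH(\Lambda_w)=0$ by (T5). If $w\ne1$, the cocore is nonzero. Then (T5) shows that $LCH(\Lambda_w)\ne0$ and that $\Lambda_w$ is not loose.

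## 6. The standard sphere and the unknot

### 6.1. The domain $Z_w$

Attach three critical handles to $D^*S^n\times D^2$, along copies of the zero section over three points of $\partial D^2$. This gives the $A_2$ Milnor fibre. Each cocore meets a closed exact Lagrangian matching sphere transversely in one point, so each cocore is nonzero.

The disjoint union of this domain with $\mathbb B\cup h_{\Lambda_w}$ is therefore a test domain. Merge its four attaching spheres by Lemma 9. Choose the gluing isometries so that the three zero sections contribute $+1,+1,-1$ in homology.

Of the three new 1-handles, one connects the two components. Cancel the other two by 2-handles disjoint from the merged sphere. By Lemma 3 we get a test domain
$$Z_w=Z^0\cup h_{S_w}.$$
Here $Z^0$ is deformation equivalent to $D^*S^n\times D^2$, which is a ball with one $n$-handle, and $[S_w]$ generates $H_n(Z^0)$.

Thus $Z_w$ is contractible. Its boundary is simply connected, since all its handles have codimension at least three. By the $h$-cobordism theorem, $Z_w$ is diffeomorphic to a ball. Let $\xi_w$ be the contact structure on its boundary.

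If $w=1$, then $Z_w$ is flexible, so $Z_w$ and $\xi_w$ are standard. If $w\ne1$, then $\mathcal W(Z_w)\ne0$. By (T5), $SH(Z_w)\ne0$ and $\xi_w$ is not standard.

### 6.2. The sphere $U_w$

Following an idea of Lazarev [L], we make $S_w$ loose by sliding it over another handle.

Take a chart $J^1D^n$ in which $S_w$ is the zero section. Let $U$ be a small standard unknot in a Darboux ball disjoint from $S_w$, centred at a point with height zero and nonzero slope. Its front is a tilted saucer crossing the front of $S_w$.

On one side of the crossing locus, $S_w$ lies directly above the upper sheet of $U$. Push a small dimple of $S_w$ towards that sheet, so that their height difference has a small positive local minimum.

Slide the handle of $S_w$ over the handle of $U$ along this Reeb chord. By [CM, §2], the new attaching sphere $S_w'$ is the cusp sum of $S_w$ with a parallel copy of $U$. That is, a disc is removed from the two sheets at the chord, and the sheets are joined along a cusp edge. Since a slide is a Weinstein homotopy,
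$$Z^0\cup h_{S_w'}\cup h_U\ \simeq\ Z_w\,\natural\,D^*S^{n+1}.\tag{3}$$

Forget $U$, and slice the front of $S_w'$ along a path from the new cusp edge to the crossing locus. The slice shows a cusp whose two branches cross, with no other sheet entering the loop they bound. This is a stabilized cusp, so it contains a zigzag after Legendrian isotopy. Near the slice the front is a product in suitable coordinates. By (T1), $S_w'$ is loose in $\partial Z^0$.

Since $[S_w']=[S_w]$, the domain $Z^0\cup h_{S_w'}$ is a flexible ball. It is therefore standard for every $w$. Let $U_w\subset\partial\mathbb B$ be the image of $U$.

**Suppose $w\ne1$.** By (T3) and (T4), the category of the right side of (3) is the product of the categories of its two summands. Both are nonzero. The left side of (3) is $\mathbb B\cup h_{U_w}$, so the cocore of $h_{U_w}$ generates this product. Its endomorphism algebra $LCH(U_w)$ therefore contains an idempotent other than $0$ and $1$. The standard unknot has $LCH=\Bbbk[a]$, which contains no such idempotent.

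**Suppose $w=1$.** Then $S_w$ is loose. Its algebraic intersection number with the belt sphere of the $n$-handle of $Z^0$ is $\pm1$. By the Whitney trick and (T1), it is Legendrian isotopic to a sphere meeting that belt sphere transversely once, as in the proof of the Weinstein $h$-cobordism theorem [CE, Chapter 14].

Carry the chart containing $U$ and the slide along this isotopy. Shrink the chart and move it along $S_w$ away from the belt sphere. Now $S_w'$ also meets the belt sphere once, and $U$ is a standard unknot in a Darboux ball that misses the belt sphere. The backward Liouville flow takes $U$ to a standard unknot in the boundary of the 0-handle.

Cancel $h_{S_w'}$ against the $n$-handle. This changes the Liouville field only in an arbitrarily small neighbourhood of their stable manifolds [CE, Chapter 12]. The trajectories through $U$ avoid that neighbourhood. After the cancellation, the Liouville flow identifies the outer boundary with the boundary of the 0-handle, and it takes $U_w$ to the standard unknot.

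## 7. Effectivity

**Finite codes.** We encode a contact structure on $S^{2n+1}\subset\mathbb R^{2n+2}$ by a contact form with rational polynomial coefficients.

We encode a Legendrian sphere by a rational polynomial path of contact forms $\alpha_t$, $t\in[0,1]$, such that $\alpha_0$ is standard and $\alpha_1$ restricts to zero on the real equator $S^n$. Gray's flow carries this equator to a Legendrian in the standard sphere.

Whether a given string is a valid code is decidable by Tarski's theorem. Every $n$-sphere in $S^{2n+1}$ is smoothly unknotted for $n\ge2$. So polynomial approximation shows that coded Legendrian spheres are $C^\infty$-dense, as are coded contact forms.

**A search principle.** Call a smooth object on a compact manifold *computable* if, in a finite atlas, it and its derivatives can be evaluated to any prescribed accuracy. Composition, inversion, gluing and flows are effective operations on such objects.

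One can enumerate a dense set of contact embeddings of a compact computable domain into a computable contact manifold. To do so, enumerate a dense family of smooth maps on a slightly larger domain. Any map sufficiently close to a contact embedding is corrected to one by Gray's flow. The conditions needed for this correction are strict inequalities on compact sets, so they can be verified in finite time whenever they hold.

The same argument applies to contactomorphisms of closed manifolds. With Moser's flow and a flux correction, it also applies to exact symplectomorphisms of $F$.

**The algorithm.** The surface $F$, the representatives of the generators of $G$, and the hypersurfaces in the two ends do not depend on $w$. By approximation we fix computable versions of them once and for all. The pair $(E_w,\mathfrak f)$ is then computed from $w$ by composing the representatives. Doubling, merging and the slide of §6.2 use fixed local models, so they are effective.

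For Lemma 10, enumerate finite sequences of handle attachments disjoint from $S$. Allow subcritical handles. Also allow critical handles along images of one fixed loose sphere in $J^1S^n$, formally isotopic to the zero section, under contact embeddings of a compact neighbourhood that contains its loose chart. In parallel, search for a contactomorphism from the resulting boundary to the standard sphere.

This search halts, by Lemma 10 and stability under small perturbations. Any successful sequence satisfies the conclusion of that lemma. Indeed, the resulting filling is flexible, and it is diffeomorphic to a ball by the Eliashberg–Floer–McDuff theorem [McD].

The cancelling 2-handles of §6.1, a diffeomorphism $\partial Z_w\cong S^{2n+1}$, and the contactomorphism defining $U_w$ are found by the same kind of search. The choice of coorientation-preserving contactomorphism does not affect any Legendrian isotopy class. This is because such a contactomorphism of the standard sphere, restricted to a Darboux ball, is contact isotopic to the inclusion.

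Finally, search for codes close enough to $\Lambda_w$, $U_w$ and $\xi_w$ to be isotopic to them. No step uses knowledge of whether $w=1$. This completes the proof of Theorem 1. Corollary 2 follows because the word problem of $Q$ is unsolvable. ∎
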